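\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\n}{\mathbf n}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Logarithmic decoupling for the sphere and the paraboloid in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $(\ell^2,L^4)$ decoupling constants of the sphere and of the elliptic paraboloid in $\R^3$ are at most a fixed power of $\log R$. The appendix deduces the bound $\|u\|_4\lesssim(\log\lambda)^c\|u\|_2$ for Laplace eigenfunctions on any flat three-dimensional torus.
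\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\Sigma\subset\R^3$ be the unit sphere $S^2$ or the paraboloid $\mathbb P^2=\{(\xi,|\xi|^2):|\xi|\le1\}$. Cover the $R^{-1}$-neighborhood of $\Sigma$ by finitely overlapping boxes $\theta$ of dimensions about $R^{-1/2}\times R^{-1/2}\times R^{-1}$. We write $D_\Sigma(R)$ for the best constant in
\[
\Big\|\sum_\theta f_\theta\Big\|_{L^4(\R^3)}\le D_\Sigma(R)\Big(\sum_\theta\|f_\theta\|_{L^4(\R^3)}^2\Big)^{1/2},
\]
where each $f_\theta$ is a Schwartz function with Fourier support in $\theta$. The exponent $4$ is the critical one. Bourgain and Demeter \cite{BD} proved $D_\Sigma(R)\le C_\epsilon R^\epsilon$, and exponential sums over a square grid give $D_{\mathbb P^2}(R)\gtrsim(\log R)^{1/4}$ (see \cite{TT}). The problem we study is whether the true loss is logarithmic.

For the parabola in $\R^2$ this is known. Keeping track of the constants in \cite{BD} yields a bound of the form $\exp((\log R)^{1-o(1)})$ \cite{Li}, but Guth, Maldague and Wang \cite{GMW} reached a power of $\log R$ with the high/low method. That method was developed further in \cite{GLY,LY}, and the sharp exponent for exponential sums on the integer parabola was found in \cite{DFGGL}.

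In $\R^3$, the logarithmic bounds that we know of concern exponential sums whose frequencies lie exactly on a paraboloid. They come from counting rectangles with the Szemer\'edi--Trotter theorem; see Pach and Sharir \cite{PS}, Herr and Kwak \cite{HK}, and, for irrational tori, \cite{WX}. On the sphere, Jing and Wu \cite{JW} bound the additive energy of any finite set $A$ by $C_\epsilon|A|^{2+\epsilon}$. None of these results bounds a decoupling constant. To our knowledge, the following is the first logarithmic bound for critical decoupling of a positively curved surface.

\begin{theorem}\label{dec}
There is an absolute constant $c$ such that, for all $R\ge2$,
\[
D_{S^2}(R)\lesssim(\log R)^c\qquad\text{and}\qquad D_{\mathbb P^2}(R)\lesssim(\log R)^c .
\]
\end{theorem}

Most of the paper is devoted to the next estimate, from which Theorem \ref{dec} follows by pigeonholing and rescaling.

\begin{theorem}\label{main}
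There is an absolute constant $c'$ such that, for all $R\ge2$ and every set $\Theta$ of boxes in the cover of $S^2$,
\[
\Big\|\sum_{\theta\in\Theta}f_\theta\Big\|_4^4\lesssim(\log R)^{c'}(\#\Theta)^2\max_\theta\|f_\theta\|_\infty^2\,\max_\theta\|f_\theta\|_2^2 .
\]
\end{theorem}

We start from the central idea of \cite{GMW}, which has its roots in \cite{GSW}. One follows the square function from small caps to large ones and stops when it first grows. At that scale it is dominated by its high frequencies, which can be estimated by orthogonality. In the plane, the high frequencies coming from different caps are essentially disjoint. In $\R^3$ they are not: all the caps along a great circle share a frequency. Our main observation is that this overlap can be played against a gain. If great circles carry many caps, then the function is a sum of few essentially planar pieces, and planar decoupling holds up to $L^6$. The loss and the gain cancel exactly. The proof does not use the theorem of Bourgain and Demeter. Its one deep input is Guth's endpoint multilinear Kakeya inequality \cite{Guth}.

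We have not tried to optimize $c$, and the corresponding question in $\R^n$, $n\ge4$, is not settled here.

Theorem \ref{dec} has the following consequence, which is proved in the appendix together with a statement about sums of three squares.

\begin{corollary}\label{eig}
Let $\mathbb T=\R^3/\Lambda$ be a flat torus. If $-\Delta u=\lambda^2u$ on $\mathbb T$ and $\lambda\ge2$, then
\[
\|u\|_{L^4(\mathbb T)}\le C_\Lambda(\log\lambda)^c\|u\|_{L^2(\mathbb T)} .
\]
\end{corollary}

\noindent For $\Lambda=\Z^3$, the divisor bound for lattice points on circles gives the factor $\exp(C\log\lambda/\log\log\lambda)$. For general $\Lambda$, \cite{BD} gives $C_\epsilon\lambda^\epsilon$.

\section{Informal outline of the argument}

This section is heuristic and is not used later. Throughout the paper, $X\lesssim Y$ stands for $X\le CY$, and $X\lessapprox Y$ stands for $X\le C(\log R)^CY$, with $C$ absolute.

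Suppose that $f$ is a sum of $n$ functions $f_\theta$ of modulus about $1$ on a large ball, and give this ball measure $1$. We want to show that $U=\{|f|\sim\alpha\sqrt n\}$ satisfies $\alpha^4|U|\lessapprox1$. Let $\D$ be the fourth power of the decoupling constant, which we do not yet know.

Let $g_s=\sum_\tau|f_\tau|^2$, where $\tau$ runs over caps of radius $s$. At the smallest scale $g_s\sim n$, and at the largest scale $g_s\sim|f|^2$. For $x\in U$ we stop at the first $s$ for which $g_s(x)>Cn$. Fix $s$, and let $\Omega$ be the union of the $s^{-1}$-balls on which we stop at this scale. A \emph{band} is the $s$-neighborhood of a great circle. Suppose that $N$ bands cover all the $\theta$, and that no band contains many more than $n/N$ of them. There are three estimates.

\medskip
\noindent\textbf{The high frequencies.} A frequency $\zeta$ with $|\zeta|\sim s$ appears in $|f_\tau|^2$ only if $\tau$ lies in the band orthogonal to $\zeta$. Plancherel's theorem, together with decoupling for each $f_\tau$, gives
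\begin{equation}\label{h1}
|\Omega|\lessapprox\D/N .
\end{equation}

\noindent\textbf{The trilinear estimate.} On each ball of $\Omega$ the mean of $|f|^2$ is still $O(n)$. If three transversal parts of $f$ are large on $U$, then trilinear restriction gives
\begin{equation}\label{h2}
\alpha^3|U|\lessapprox|\Omega| .
\end{equation}

\noindent\textbf{The planar estimate.} Write $f=\sum f_\ell$, with one term for each band. On $U$, a typical $|f_\ell|$ exceeds its usual size by the factor $\alpha N^{-1/2}$. By $L^6$ decoupling for the circle, this happens on a set $U_\ell$ of measure $\lessapprox N^3\alpha^{-6}$. This set is a union of parallel segments of length $s^{-1}$. A bilinear estimate controls the integrals of $|f|^2$ over such segments in $L^2$. It gives $\alpha^2|U|\lessapprox|\Omega|^{1/2}|U_\ell|^{1/2}$, that is,
\begin{equation}\label{h3}
\alpha^5|U|\lessapprox N^{3/2}|\Omega|^{1/2} .
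\end{equation}

The geometric mean of \eqref{h2} and \eqref{h3} is $\alpha^4|U|\lessapprox(N|\Omega|)^{3/4}$, which is $\lessapprox\D^{3/4}$ by \eqref{h1}. The parameter $N$ has disappeared, and the power of $\D$ is less than $1$. Hence $\D\lessapprox1$. Since this inequality is used only once, logarithmic losses in its proof do no harm.

\subsection{Technical points}

First, we need transversality. Expanding $\|f\|_4^4$ produces four caps at the corners of a rectangle. The rectangle may be very thin, but three of its corners become uniformly transversal after a parabolic rescaling adapted to the short side.

Second, $N$ depends on the scale, and different parts of $\Theta$ have different values of $N$. We cannot afford to pigeonhole at every scale. Lemma \ref{stop} uses a telescoping sum to find, among $\lessapprox1$ fixed subsets of $\Theta$, one to which all three estimates apply.

Third, the planar estimate must involve the pointwise value of the square function. We prove such a version in Proposition \ref{planar}, by pruning wave packets as in \cite{GMW}.

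\section{Proof of Theorem \ref{main} -- the rectangular case}

\subsection{Statement of Proposition \ref{rect}}\label{setup}

From now on $\delta$ is a small power of $2$ comparable to $R^{-1/2}$, and boxes are labeled by points of the sphere. Precisely, $\Theta\subset S^2$ is a $\delta$-separated set within distance $1/100$ of $(0,0,1)$, and $\widehat{f_\theta}$ is supported in
\[
\NN(\theta)=\{\theta+\zeta:\ |\zeta|\le\delta,\ |\zeta\cdot\theta|\le\delta^2\}.
\]
Any family as in Theorem \ref{main} splits into $O(1)$ rotated families of this form, even if its boxes are dilated by a bounded factor. We normalize so that
\[
\|f_\theta\|_\infty\le1,\qquad\|f_\theta\|_2^2\le E .
\]
For $P\subset\Theta$ put $f_P=\sum_{\theta\in P}f_\theta$ and $\NN(P)=\bigcup_{\theta\in P}\NN(\theta)$. By orthogonality, $\|f_P\|_2^2\lesssim E\,\#P$. All $\xi,\xi'\in\NN(\Theta)$ have squared length $1+O(\delta^2)$, so
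\begin{equation}\label{sph}
(\xi'-\xi)\cdot(\xi'+\xi)=O(\delta^2),\qquad(\xi'-\xi)\cdot\xi=-\tfrac12|\xi'-\xi|^2+O(\delta^2).
\end{equation}
Let $\D$ be the least number $\ge1$ such that
\begin{equation}\label{defD}
\|f_P\|_4^4\le\D\,(\#P)^2E\qquad\text{for all }P\subset\Theta .
\end{equation}
Theorem \ref{main} will follow from $\D\lessapprox1$.

An \emph{$s$-band} is a set $\{\omega\in S^2:|\omega\cdot\n|\le C_1s\}$, where $\n$ is a unit vector. The constant $C_1$ is fixed in Lemma \ref{hl}. After that we fix a sufficiently small absolute constant $\kappa>0$.

\begin{definition}\label{defrect}
Four sets $\Theta_1,\dots,\Theta_4\subset\Theta$ \emph{form a rectangle} if there are points $\xi_i\in\NN(\Theta_i)$ with $\xi_2-\xi_1=\xi_4-\xi_3$ such that the numbers $\rho=|\xi_2-\xi_1|$ and $\rho'=|\xi_3-\xi_1|$ satisfy
\[
\rho\le\kappa\rho',\qquad\NN(\Theta_i)\subset\overline{B}(\xi_i,\kappa\rho)\quad(1\le i\le4).
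\]
\end{definition}

In this situation $\delta\le\kappa\rho$ and $\rho'\le1/10$.

\begin{prop}\label{rect}
If $\Theta_1,\dots,\Theta_4$ form a rectangle and $n_i=\#\Theta_i$, then
\[
\int_{\R^3}\min_{1\le i\le4}\frac{|f_{\Theta_i}|^4}{n_i^2}\lessapprox\D^{3/4}E .
\]
\end{prop}

\subsection{Weights and square functions}\label{weights}

Let $|\cdot|_*$ be a norm on $\R^d$, $d\le3$, with dual unit ball $B^*$. Its \emph{weight of order $m$} is the multiple $W$ of $(1+|z|_*)^{-m}$ with integral $1$; we only use $m=10$ and $m=20$. A function $g\ge0$ is \emph{$m$-moderate} if $g(x+z)\lesssim(1+|z|_*)^mg(x)$ for all $x,z$. The weight $W$ is $m$-moderate. This property is preserved by sums and by convolution with nonnegative functions.

We use the following elementary facts, which are uniform in the norm.

\begin{itemize}
\item[(W1)] If $\widehat u$ is supported in a translate of $\Lambda B^*$ with $\Lambda\ge1$, then $|u|^2\lesssim\Lambda^d|u|^2*W$. To see this, write $u$ as its convolution with a reproducing kernel and apply Cauchy--Schwarz.

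\item[(W2)] Suppose that the functions $\widehat{u_k}$ are supported in balls of radius $O(s)$, and that each ball of radius $s$ contains $O(1)$ of the centers. If $V$ is $10$-moderate for the norm $s|z|$, then $|\sum u_k|^2*V\lesssim\sum|u_k|^2*V$. This is Plancherel's theorem, applied with a smooth cutoff on each ball of radius $1/s$.

\item[(W3)] There is a Schwartz function $\varphi\ge0$ with $\int\varphi=1$ and Fourier support in $B^*$, such that $\tilde\varphi=(1+|z|_*)^m\varphi$ has integral $O(1)$. If $a\ge0$ is $m$-moderate and $Y\subset\R^d$, then
\[
a\cdot(\one_Y*\varphi)\lesssim(a\one_Y)*\tilde\varphi,\qquad\one_{\{a>\lambda\}}*\varphi\le\lambda^{-1}a*\varphi\lesssim a/\lambda .
\]
\end{itemize}

An \emph{$s$-square} is a half-open dyadic square $\tau\subset\R^2$ of side $s\in[\delta,1]$. For $P\subset\Theta$, let $P_\tau$ be the set of points of $P$ whose first two coordinates lie in $\tau$. If $\Theta_\tau\ne\emptyset$, fix $\omega_\tau\in\Theta_\tau$, and let $W_\tau$ be the weight of order $10$ for the norm
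\[
|z|_\tau=s|z\times\omega_\tau|+s^2|z| .
\]

\begin{definition}
For $P\subset\Theta$ let
\[
g_\tau[P]=\#P_\tau+|f_{P_\tau}|^2*W_\tau,\qquad g_s[P]=\sum_{s\text{-squares }\tau}g_\tau[P].
\]
\end{definition}

The function $g_\tau[P]$ is $10$-moderate for $|\cdot|_\tau$. By \eqref{sph} and (W1), $|f_{P_\tau}|^2\lesssim g_\tau[P]$. Neighboring scales have comparable weights, so
\begin{equation}\label{step}
g_\delta[P]\lesssim\#P,\qquad g_s[P]\lesssim g_{s/2}[P]\quad(s>\delta).
\end{equation}

\subsection{The high/low lemma}

\begin{lemma}[High/low lemma]\label{hl}
Suppose that every $(s/2)$-band contains at most $\nu$ points of $P$. Then there is a function $h\ge0$ with
\[
g_s[P]\le C\,\#P+h,\qquad\|h\|_2^2\lessapprox\D\,\nu\,\#P\,E .
\]
\end{lemma}

\begin{proof}
Each $|f_{P_\tau}|^2$ has Fourier support in a ball $|\zeta|\le C's$. Choose a Schwartz function $\eta$ whose Fourier transform is compactly supported and equals $1$ for $|\zeta|\le C'$. Put $\widehat{\eta_t}(\zeta)=\widehat\eta(\zeta/t)$. Then, summing over dyadic $t$,
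\[
|f_{P_\tau}|^2=|f_{P_\tau}|^2*\eta_\delta+\sum_{\delta<t\le s}|f_{P_\tau}|^2*(\eta_t-\eta_{t/2}).
\]
In the first term, only the products $f_\theta\overline{f_{\theta'}}$ with $|\theta-\theta'|\lesssim\delta$ survive. So this term is $O(\#P_\tau)$.

Now fix $t$. Its contribution to $g_s[P]$ is the sum of the functions
\[
h_{\sigma,\sigma'}=(f_{P_\sigma}\overline{f_{P_{\sigma'}}})*(\eta_t-\eta_{t/2})*W_\tau,
\]
where $\sigma,\sigma'$ are $t$-squares at distance $O(t)$ inside a common $s$-square $\tau$. Put $m_{\sigma,\sigma'}=\#P_\sigma+\#P_{\sigma'}$. By \eqref{defD}, $\|h_{\sigma,\sigma'}\|_2^2\lesssim\D\,m_{\sigma,\sigma'}^2E$.

If $\widehat{h_{\sigma,\sigma'}}(\zeta)\ne0$, then $|\zeta|\sim t$, and \eqref{sph} gives $|\zeta\cdot\theta|\lesssim t^2$ for all $\theta\in P_\sigma\cup P_{\sigma'}$. For $C_1$ large, these points lie in the $(s/2)$-band with normal $\zeta/|\zeta|$. Each square belongs to $O(1)$ pairs. So for a given $\zeta$, the numbers $m_{\sigma,\sigma'}$ of the contributing pairs add up to $O(\nu)$. By Plancherel and Cauchy--Schwarz,
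\[
\Big\|\sum h_{\sigma,\sigma'}\Big\|_2^2\lesssim\nu\sum\frac{\|h_{\sigma,\sigma'}\|_2^2}{m_{\sigma,\sigma'}}\lesssim\D\,\nu\,\#P\,E .
\]
Let $h$ be the sum of $|\sum h_{\sigma,\sigma'}|$ over the $O(\log R)$ values of $t$.
\end{proof}

\subsection{Pruning wave packets along a great circle}

The next proposition is the planar refined decoupling inequality of \cite{GIOW} with a logarithmic constant. Its proof is a variant of the argument of \cite{GMW}, from which we take the gaps between arcs, the pruning and the stopping rule. We expand the pruned square functions by a pointwise identity, much as in the non-archimedean argument of \cite{GLY}, so that no constants accumulate.

Let $\phi\in C^2(\R)$ satisfy $1\le\phi''\le2$. On $\R^2$ consider the norms
\[
|(x,t)|_{\xi_0,s}=s|x+t\phi'(\xi_0)|+s^2|t|,
\]
with dual balls $\{|\xi|\le s,\ |\eta-\phi'(\xi_0)\xi|\le s^2\}$.

\begin{prop}\label{planar}
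Let $\delta\le s\le1$, and let the points $\xi_k\in[-1,1]$ be $10s$-separated. Let $F_k$ be Schwartz functions with Fourier support in $\{|\xi-\xi_k|\le s,\ |\eta-\phi(\xi)|\le s^2\}$. Let $g_k$ be $10$-moderate for $|\cdot|_{\xi_k,s}$, with $|F_k|^2\lesssim g_k$ and $1\le g_k\lesssim\delta^{-4}$. Put $g=\sum g_k$. Then
\[
\int_{\R^2}\Big|\sum_kF_k\Big|^6g^{-2}\lessapprox\sum_k\|F_k\|_2^2 .
\]
\end{prop}

\begin{proof}
\textbf{Step 1: making gaps.} Let $K=\lceil100\log_2(1/\delta)\rceil$ and $s_j=K^js$. Let $J$ be the least integer with $s_{J-1}\ge1$. Choose $y\in[0,s_J]$ uniformly at random, and keep the index $k$ if
\[
\operatorname{dist}(\xi_k,y+s_j\Z)\ge10s_{j-1}\qquad\text{for }1\le j\le J .
\]
Every index is kept with the same probability $p\ge1-20J/K\ge1/2$. Thus $\sum F_k$ is $p^{-1}$ times the expectation of the sum over the kept indices. By Minkowski's inequality in $L^6(g^{-2})$, we may fix $y$ and sum over the kept indices only.

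These indices form a tree. The nodes of level $0$ are the singletons. A node of level $j\ge1$ is a nonempty set consisting of all kept $k$ for which $\xi_k$ lies in one interval of the grid $y+s_j\Z$. There is at most one node of level $J$, and every node has at most $K$ children. For $j\ge1$, points of distinct nodes of level $j$ are $20s_{j-1}$-separated. For a node $\sigma$, let $\xi_\sigma$ be one of its points, and write
\[
F_\sigma=\sum_{k\in\sigma}F_k,\qquad g_\sigma=\sum_{k\in\sigma}g_k,\qquad E_\sigma=\sum_{k\in\sigma}\|F_k\|_2^2 .
\]

\textbf{Step 2: reduction to two siblings.} We use the broad/narrow argument of \cite{BG}. At any point, $|F_\sigma|$ is at most the largest of the values $|F_{\sigma'}|$ over its children $\sigma'$, plus $K$ times the second largest. Following the largest child down the tree gives
\[
\Big|\sum F_k\Big|\le\max_k|F_k|+JK\max_{\sigma_1\ne\sigma_2\text{ siblings}}\min(|F_{\sigma_1}|,|F_{\sigma_2}|).
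\]
Clearly $\int|F_k|^6g^{-2}\lesssim\|F_k\|_2^2$. Fix a node $\sigma$ of level $m\ge1$ with children $\sigma_1\ne\sigma_2$, and put $\beta=\min(|F_{\sigma_1}|,|F_{\sigma_2}|)$. Since $\sum_\sigma E_\sigma\lessapprox\sum\|F_k\|_2^2$, it is enough to prove $\int\beta^6g^{-2}\lessapprox E_\sigma$.

The set where $\beta^2\le g$ contributes at most $\int\beta^2\le E_\sigma$. Elsewhere $1\le g\le\beta^2\lesssim\delta^{-6}$, so $\beta$ and $g$ take $\lessapprox1$ dyadic values. It remains to show that
\begin{equation}\label{lev}
\alpha^6|U|\lessapprox\gamma^2E_\sigma,\qquad U=\{\beta>\alpha,\ g\le\gamma\}.
\end{equation}

\textbf{Step 3: pruning.} Let $\lambda>0$ be a parameter. For a node $\tau\subset\sigma$ of level $j$, let $W_\tau$ (of order $20$) and $\varphi_\tau$ be the functions of \S\ref{weights} for the norm $|\cdot|_{\xi_\tau,s_{j-1}}$. Put $u_{\{k\}}=F_k$, and define recursively
\[
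a_\tau^2=|u_\tau|^2*W_\tau,\qquad v_\tau=(\one_{\{a_\tau\le\lambda\}}*\varphi_\tau)\,u_\tau,\qquad u_\tau=\sum_{\tau'\text{ child of }\tau}v_{\tau'}\quad(j\ge1).
\]
The multiplication at level $j$ changes $\xi$ by at most $s_{j-1}$, and $\eta-\phi(\xi)$ by $O(s_js_{j-1})$. So $u_\tau$ and $v_\tau$ have Fourier support in
\begin{equation}\label{supp}
\big\{\operatorname{dist}(\xi,\{\xi_k\}_{k\in\tau})\le s+2s_{j-1},\quad|\eta-\phi(\xi)|\lesssim s_j^2\big\}.
\end{equation}
For distinct nodes of level $j\ge0$, these sets are $s_{j-1}$-separated in $\xi$. By (W1), $|u_\tau|\lessapprox a_\tau$, and then (W3) gives
\begin{equation}\label{prune}
|v_\tau|\le|u_\tau|,\qquad|v_\tau|\lessapprox\lambda,\qquad|u_\tau-v_\tau|\lessapprox a_\tau^2/\lambda .
\end{equation}
Orthogonality and the first inequality give $\|v_\tau\|_2^2\le\|u_\tau\|_2^2\le E_\tau$.

\textbf{Step 4: high and low parts.} For $0\le j<m$, let $G_j$ be the sum of $a_\tau^2$ over the nodes $\tau\subset\sigma$ of level $j$. The weights of a node and of its children agree up to a factor $K^{O(1)}$, so $G_j\lessapprox G_{j-1}$. We claim that, for an absolute constant $c_1$,
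\begin{equation}\label{Ghl}
G_j\le K^{c_1}g_\sigma+H_j,\qquad H_0=0,\qquad\|H_j\|_2^2\lessapprox\lambda^2E_\sigma .
\end{equation}

For a node $\tau$ of level $i\ge1$, let $h_\tau=|u_\tau|^2-\sum_{\tau'}|v_{\tau'}|^2$, where $\tau'$ runs over its children. This is the sum of the cross terms, so $\|h_\tau\|_2^2\lessapprox\lambda^2E_\tau$ by \eqref{prune}. By \eqref{supp}, its Fourier support lies in
\[
\{|\xi|\ge s_{i-2},\ |\eta-\phi'(\xi_\tau)\xi|\lesssim s_i^2\}.
\]
For fixed $i$, these sets overlap $O(K^2)$ times. Since $|v_{\tau'}|\le|u_{\tau'}|$, induction on the level gives
\[
|u_\tau|^2\le\sum_{k\in\tau}|F_k|^2+\sum_{\tau'\subset\tau,\ \operatorname{level}(\tau')\ge1}h_{\tau'} .
\]
Convolve this with $W_\tau$ and sum over the nodes $\tau$ of level $j$. For $k\in\tau$ we have $|\cdot|_{\xi_k,s}\lesssim K^2|\cdot|_{\xi_\tau,s_{j-1}}$, and hence $|F_k|^2*W_\tau\lessapprox g_k$. Convolution with $W_\tau$ enlarges neither the Fourier support nor the $L^2$ norm of $h_{\tau'}$. Plancherel's theorem, applied one level at a time, now gives \eqref{Ghl}.

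\textbf{Step 5: stopping.} For $z\in U$, let $j=j(z)$ be the least $j<m$ with $G_j(z)>K^{c_1+1}\gamma$. If there is none, let $j=m-1$. By Step 4, $G_i(z)\lessapprox\gamma$ for all $i\le j$. For $l=1,2$, let $F_{l,j}$ be the sum of $u_\tau$ over the nodes $\tau\subset\sigma_l$ of level $j$. By \eqref{prune},
\[
|F_{\sigma_l}(z)-F_{l,j}(z)|\lessapprox\lambda^{-1}\sum_{i<j}G_i(z)\lessapprox\gamma/\lambda .
\]
No constant so far depends on $\lambda$. Choose $\lambda=K^{c_2}\gamma/\alpha$ with $c_2$ large. Then $|F_{l,j}(z)|\ge\alpha/2$.

Suppose that the threshold is never exceeded at some $z\in U$. Then $\alpha^2\lesssim|u_{\sigma_1}(z)|^2\lessapprox\gamma$, and \eqref{lev} follows from $\alpha^2|U|\le E_\sigma$. So we may assume that it is exceeded at every point of $U$.

Fix $j$ and let $U_j=\{z\in U:j(z)=j\}$. Tile the plane by translates $Q$ of
\[
\{|x+t\phi'(\xi_\sigma)|\le s_j^{-1},\quad|t|\le(s_js_m)^{-1}\}.
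\]
Both $G_j$ and $g_\sigma$ are moderate for the norm with this unit ball. If $Q$ meets $U_j$, then \eqref{Ghl} forces $H_j\ge\gamma$ on all of $Q$. So these tiles have total area $\lessapprox\lambda^2\gamma^{-2}E_\sigma\lessapprox\alpha^{-2}E_\sigma$.

On each such tile we use the C\'ordoba--Fefferman argument. Let $\chi_Q$ be a Schwartz function adapted to $Q$, with $|\chi_Q|\ge1$ on $Q$ and Fourier support in the dual parallelogram. Put $\tilde\phi(\xi)=\phi(\xi)-\phi'(\xi_\sigma)\xi$, so that $|\tilde\phi'|\lesssim s_m$ near $\sigma$. For nodes $\tau_l\subset\sigma_l$ of level $j$, the frequencies of $\chi_Qu_{\tau_1}u_{\tau_2}$ satisfy
\[
\xi=\xi_{\tau_1}+\xi_{\tau_2}+O(s_j),\qquad\eta-\phi'(\xi_\sigma)\xi=\tilde\phi(\xi_{\tau_1})+\tilde\phi(\xi_{\tau_2})+O(s_js_m).
\]
The convex hulls of the points of $\sigma_1$ and of $\sigma_2$ are $s_{m-2}$-separated. By the mean value theorem, $(\xi,\eta)$ determines $\xi_{\tau_1}$ and $\xi_{\tau_2}$ up to $O(K^2s_j)$. Therefore
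\[
\alpha^4|U_j\cap Q|\lesssim\int|\chi_QF_{1,j}F_{2,j}|^2\lessapprox\int|\chi_Q|^2G_j^2\lessapprox\gamma^2|Q| .
\]
Summing over $Q$ and $j$ proves \eqref{lev}.
\end{proof}

\begin{lemma}[One band]\label{band}
Let $s\le\kappa$ be dyadic with $s\ge\delta$, let $\n$ be a unit vector, and let $P\subset\Theta$ be nonempty with $|\theta\cdot\n|\le2C_1s$ for all $\theta\in P$. Put
\begin{equation}\label{star}
H=\frac{|f_P|^3}{g_s[P]},\qquad H^*(x)=\sup_{|y|\le4/s}H(x+y\n).
\end{equation}
Then $\|H^*\|_2^2\lessapprox E\,\#P$.
\end{lemma}

\begin{proof}
Restrict $f_{P_\tau}$ to a plane orthogonal to $\n$. Its Fourier support lies in the projection of $\NN(P_\tau)$ to $\n^\perp$. Since $|\xi\cdot\n|\lesssim s$ on $\NN(P)$, this projection has diameter $O(s)$ and lies within $O(s^2)$ of the unit circle.

In suitable coordinates, the relevant arc is part of the graph of $\phi(\xi)=-\sqrt{1-\xi^2}$ over $|\xi|\le1/2$. Extend $\phi$ to $\R$ with $1\le\phi''\le2$. Let $\xi_\tau$ be the first coordinate of the projection of $\omega_\tau$. Each interval of length $s$ contains $O(1)$ of the $\xi_\tau$. The normal line $\R(-\phi'(\xi_\tau),1)$ makes an angle $O(s)$ with $\omega_\tau$, so $|z|_\tau\lesssim|z|_{\xi_\tau,s}$ for $z\in\n^\perp$.

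We may thus split the squares $\tau$ into $O(1)$ families and apply Proposition \ref{planar} at scale $O(s)$, with the functions $g_\tau[P]$ in the role of $g_k$. Integrating over all the planes gives
\[
\|H\|_2^2\lessapprox\sum_\tau\|f_{P_\tau}\|_2^2\lesssim E\,\#P .
\]

The function $y\mapsto f_P(x+y\n)$ has Fourier support in $[-Cs,Cs]$. Hence
\[
\sup_{|y|\le4/s}|f_P(x+y\n)|^6\lesssim s\int|f_P(x+y\n)|^6(1+s|y|)^{-22}\,dy .
\]
As $g_s[P]$ is $10$-moderate for the norm $s|z|$, it follows that
\[
H^*(x)^2\lesssim s\int H(x+y\n)^2(1+s|y|)^{-2}\,dy .
\]
So $\|H^*\|_2\lesssim\|H\|_2$.
\end{proof}

\subsection{Local multilinear estimates}

For the rest of the section, $\Theta_1,\dots,\Theta_4$ form a rectangle. Let $\e_3=\xi_1/|\xi_1|$, let $\e_2$ be the direction of the projection of $\xi_2-\xi_1$ to $\e_3^\perp$, and let $\e_1=\e_2\times\e_3$. In this basis put
\[
A=\operatorname{diag}(\rho,\rho,\rho^2),\qquad v_1=(0,0,1),\quad v_2=(0,1,1),\quad v_3=(1,0,0).
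\]
We claim that, for $i=1,2,3$,
\begin{equation}\label{dir}
A\xi\text{ makes an angle }O(\kappa)\text{ with the line }\R v_i\text{ whenever }|\xi-\xi_i|\le\kappa\rho .
\end{equation}
By \eqref{sph}, $\xi_2-\xi_1=\rho\e_2+O(\rho^2)$. So $A\xi=\rho^2(v_i+O(\kappa))$ for $i=1,2$. Next,
\[
2(\xi_2-\xi_1)\cdot(\xi_3-\xi_1)=|\xi_1|^2-|\xi_2|^2-|\xi_3|^2+|\xi_4|^2=O(\delta^2).
\]
Hence the second coordinate of $\xi_3-\xi_1$ is $O(\rho)$. Its third coordinate is at most $\rho'/10$ in absolute value, by \eqref{sph}. Its first coordinate therefore has size $\sim\rho'$. For $i=3$, then, the first coordinate of $A\xi$ has size $\sim\rho\rho'$ and the others are $O(\rho^2)$. This proves \eqref{dir}.

Let $\delta\le s\le\rho$. Tile $\R^3$ by cubes of side $\rho/s$, and call their images under $A^{-1}$ the \emph{$s$-cells}. Let $V_s$ be the weight of order $10$ for the norm $(s/\rho)|Az|$.

We use Guth's theorem \cite{Guth} in the following form. Consider three finite families of tubes of radius $M$ in $\R^3$, such that any three unit direction vectors, one from each family, have determinant $\gtrsim1$ in absolute value. Then for all coefficients $c_T\ge0$,
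\begin{equation}\label{kak}
\int\prod_{i=1}^3\Big(\sum_{T\text{ in family }i}c_T\one_T\Big)^{1/2}\lesssim M^3\prod_{i=1}^3\Big(\sum_{T\text{ in family }i}c_T\Big)^{1/2}.
\end{equation}
By approximation, the sums may be replaced by integrals over translates of tubes.

Part (a) of the next lemma is the trilinear restriction theorem of \cite{BCT}, with the logarithmic constant that \eqref{kak} provides (see \cite{Ben}). We give the proof because the third surface is not of bounded size after rescaling. Part (b) is a relative of the bilinear Radon transform estimates of Planchon and Vega \cite{PV}.

\begin{lemma}\label{local}
Let $Q$ be an $s$-cell. For $i=1,2,3$, let $u_i$ be a Schwartz function with Fourier support in $\NN(\Theta_i)$, such that $|u_i|^2*V_s\lesssim1$ at some point of $Q$. Put $b=\min_i|u_i|$.
\begin{itemize}
\item[(a)] We have $\int_Qb^3\lessapprox|Q|$.
\item[(b)] Let $\n$ be a unit vector with $|\n\cdot\e_3|\le1/2$. For any continuous $H\ge0$, with $H^*$ defined as in \eqref{star},
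\[
\int_Qb^2H\lesssim|Q|^{1/2}\|H^*\|_{L^2(2Q)} .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Change variables to $X=Ax$, with frequencies $\Xi=A^{-1}\xi$. Then $Q$ is a cube of side $L=\rho/s\le\rho/\delta$. Let $S_i=A^{-1}\NN(\Theta_i)$. We have $|\xi'-\xi|\le\rho|\Xi'-\Xi|$ and $|Az|\ge\rho^2|z|$. So \eqref{sph} and \eqref{dir} give, for $\Xi,\Xi'\in S_i$,
\begin{equation}\label{flat}
\Big|(\Xi'-\Xi)\cdot\frac{A\xi}{|A\xi|}\Big|\lesssim|\Xi'-\Xi|^2+L^{-2},\qquad|(\Xi'-\Xi)\cdot v_i|\lesssim\kappa|\Xi'-\Xi|+L^{-2}.
\end{equation}
For the second bound we applied \eqref{dir} to $(\xi+\xi')/2$. Also, $S_1$ has diameter $O(1)$.

(a) Let $w_M$ be the weight of order $10$ for the norm $|X|/M$, and put
\[
p_M=\prod_{i=1}^3(|u_i|^2*w_M)^{1/2}.
\]
By hypothesis $p_L\lesssim1$ on $Q$. We claim that, for $1\le M\le L^{1/2}$ and every cube $Q'$ of side $M^2$,
\begin{equation}\label{onestep}
\int_{Q'}p_M\lesssim\int_{Q'}p_{M^2}.
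\end{equation}

Write $u_i=\sum_{q\in\Z^3}u_{i,q}$, using a smooth partition of unity $\chi(M\Xi-q)$ with $\chi$ compactly supported. Then
\[
|u_i|^2*w_M\lesssim\sum_q|u_{i,q}|^2*w_M,\qquad\sum_q|u_{i,q}|^2\lesssim|u_i|^2*w_M .
\]
The first bound is (W2). The second follows from Parseval's identity and Cauchy--Schwarz, since the numbers $u_{i,q}(X)$ are the Fourier coefficients of the $M\Z^3$-periodization of $Y\mapsto u_i(X-Y)\check\chi(Y/M)$.

By \eqref{flat}, a nonzero $u_{i,q}$ has Fourier support in a box dual, up to constants, to a tube $T_q$ of radius $M$ and length $M^2$ centered at $0$. By \eqref{dir}, this tube makes an angle $O(\kappa)$ with $v_i$. Let $W_q$ be the weight of order $20$ for the norm with unit ball $T_q$. Then (W1) applies, and $W_q\lesssim M^{-4}W_q*\one_{T_q}$. Hence
\[
|u_i|^2*w_M\lesssim M^{-4}\sum_q\mu_{i,q}*\one_{T_q},\qquad\mu_{i,q}=|u_{i,q}|^2*W_q*w_M .
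\]
On $Q'$, only the restriction of $\mu_{i,q}$ to $10Q'$ matters. So \eqref{kak} gives
\[
\frac1{|Q'|}\int_{Q'}p_M\lesssim\prod_{i=1}^3\Big(\frac1{|Q'|}\sum_q\int_{10Q'}\mu_{i,q}\Big)^{1/2}.
\]
Since $W_q*w_{M^2}\lesssim w_{M^2}$ and $w_M*w_{M^2}\lesssim w_{M^2}$, the $i$th bracket is $\lesssim|u_i|^2*w_{M^2}$ at every point of $Q'$. This proves \eqref{onestep}.

Apply \eqref{onestep} with $M=L^{1/2},L^{1/4},\dots$ until $M\le2$, each time covering $Q$ by boundedly overlapping subcubes. There are $O(\log\log R)$ steps, each costing a constant, so $\int_Qp_M\lessapprox|Q|$ for some $M\in[1,2]$. Finally, on each cube of side $M$ we bound $u_1$ in $L^\infty$ by (W1), and $u_2,u_3$ in $L^2$. This gives $\int_Q|u_1u_2u_3|\lesssim\int_Qp_M$, and (a) follows.

(b) Let $v=A\n/|A\n|$. Since $v_1,v_2,v_3$ is a basis, there are $i\ne j$ with $|\det(v_i,v_j,v)|\gtrsim1$. Let $\chi_Q$ be a Schwartz function adapted to $Q$, with $|\chi_Q|\ge1$ on $Q$ and Fourier support in $B(0,1/L)$. Put $F=\chi_Qu_i$ and $G=\chi_Qu_j$. Then $\|F\|_2^2$ and $\|G\|_2^2$ are $O(L^3)$.

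Write points as $Z+yv$ with $Z\in v^\perp$. Let $F_\eta(Z)$ and $G_\eta(Z)$ be the Fourier transforms in $y$, and let $S_\eta,S'_\eta\subset v^\perp$ be their Fourier supports in $Z$. Let $\Delta$ be the difference of two points of $S_\eta\cap(\Xi_0-S'_{\eta'})$. Then $\Delta\cdot v=0$, and by \eqref{flat} both $|\Delta\cdot v_i|$ and $|\Delta\cdot v_j|$ are $\lesssim\kappa|\Delta|+L^{-1}$. For small $\kappa$ this forces $|\Delta|\lesssim L^{-1}$. So the intersection has area $O(L^{-2})$, and Plancherel and Cauchy--Schwarz give
\[
\|F_\eta G_{\eta'}\|_2^2\lesssim L^{-2}\|F_\eta\|_2^2\|G_{\eta'}\|_2^2 .
\]
Integrating in $\eta$ and $\eta'$, we find
\begin{equation}\label{xray}
\int_{v^\perp}\Big(\int b^2\one_Q\,dy\Big)^2dZ\le\int_{v^\perp}\Big(\int|F|^2dy\Big)\Big(\int|G|^2dy\Big)dZ\lesssim L^4 .
\end{equation}

Let $\tilde H(Z)$ be the supremum of $H$ on the chord $Q\cap(Z+\R v)$, or $0$ if the chord is empty. Since $|A\n|\ge\frac{\sqrt3}2\rho$, the supremum defining $H^*$ extends over a distance at least $3L$ on each side. So if the chord is nonempty, then $H^*\ge\tilde H(Z)$ on a segment of $2Q\cap(Z+\R v)$ of length $L$. Thus $L\|\tilde H\|_2^2\le\|H^*\|_{L^2(2Q)}^2$. By \eqref{xray} and Cauchy--Schwarz,
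\[
\int_Qb^2H\lesssim L^2\|\tilde H\|_2\le L^{3/2}\|H^*\|_{L^2(2Q)} .\qedhere
\]
\end{proof}

\subsection{The sets $\Omega_{s,\nu}$}

Definition \ref{defrect} is symmetric under exchanging the pairs $(1,2)$ and $(3,4)$. The exchange produces a second family of $s$-cells and a second weight $V_s'$. We say that the first family \emph{belongs to} $\Theta_1$ and $\Theta_2$, and the second to $\Theta_3$ and $\Theta_4$. In this subsection all scales are dyadic numbers in $[\delta,\rho]$, and $s_*$ is the largest of them. Put
\[
G_s[P]=g_s[P]*(V_s+V_s').
\]

An $s$-cell belonging to $\Theta_i$ has dimensions $s^{-1}\times s^{-1}\times(s\rho)^{-1}$, and its long axis makes an angle $O(\rho)$ with every point of $\Theta_i$. So its diameter in the norm $|\cdot|_\tau$ is $O(1)$ whenever $\tau$ is a $t$-square with $t\le s$ and $(\Theta_i)_\tau\ne\emptyset$. Together with \eqref{step} and (W2), this gives the following for $P\subset\Theta_i$.
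\begin{itemize}
\item[(G1)] For $t\le s$, the functions $g_t[P]$ and $G_t[P]$ vary by at most a constant factor on each $s$-cell belonging to $\Theta_i$, and on each translate of one. In particular, $g_s[P]\lesssim G_s[P]$.
\item[(G2)] $G_\delta[P]\lesssim\#P$, and $G_s[P]\lesssim G_{s/2}[P]$ for $s>\delta$.
\item[(G3)] $|f_P|^2*(V_s+V'_s)\lesssim G_s[P]$.
\end{itemize}

\begin{lemma}[Stopping lemma]\label{stop}
Fix $i$ and let $n=n_i$. There is a family $\PP$ of $\lessapprox1$ subsets of $\Theta_i$, and for each scale $s$ and dyadic $\nu\in[1,2n]$ there is a union $\Omega_{s,\nu}$ of $s$-cells belonging to $\Theta_i$, such that
\begin{equation}\label{omega}
|\Omega_{s,\nu}|\lessapprox\D E\,\nu/n
\end{equation}
and the following holds. If $|f_{\Theta_i}(x)|^2\ge C_3n$, where $C_3$ is an absolute constant, then there are $P\in\PP$, $s$ and $\nu$ such that
\begin{itemize}
\item[(i)] $|f_{\Theta_i}(x)|\lessapprox|f_P(x)|$;
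\item[(ii)] $P$ is covered by at most $3n/\nu$ $s$-bands;
\item[(iii)] $G_t[P](x)\lesssim n$ for all $t\le s$;
\item[(iv)] $x\in\Omega_{s,\nu}$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{The family.} For each $\nu$ we label the points of $\Theta_i$ by scales. Run through $a=\delta,2\delta,\dots,s_*$. At stage $a$, as long as some $a$-band contains at least $\nu$ unlabeled points, give those points the label $a$. At the end, give all remaining points the label $s_*$; they lie in a single $s_*$-band. Let $\Theta_a^\nu$ be the set of points with label $a$. Then:
\begin{itemize}
\item $\Theta_a^\nu$ is covered by at most $n/\nu+1\le3n/\nu$ $a$-bands;
\item if $\delta<t\le a$, then each $(t/2)$-band contains fewer than $\nu$ points of $\Theta_a^\nu$;
\item for $\nu=1$ all labels equal $\delta$, and for the largest value $\nu_*>n$ all labels equal $s_*$.
\end{itemize}
Let $\PP$ consist of all the sets $\Theta_a^\nu\cap\Theta_{a'}^{\nu'}$. It contains $\Theta_i$.

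\textbf{The sets.} Let $C_2$ be a large constant. Let $\Omega_{s,\nu}$ be the union of the $s$-cells that contain a point where $G_t[P']>C_2n$, for some $t\le s$ and some $P'\in\PP$ with at most $2\nu$ points in each $(t/2)$-band. For such a pair $(t,P')$, Lemma \ref{hl} gives
\[
G_t[P']\le2Cn+h*(V_t+V_t'),\qquad\|h\|_2^2\lessapprox\D\nu nE .
\]
If $C_2$ is large, then (G1) shows that $h*(V_t+V_t')\ge n$ on the whole cell. There are $\lessapprox1$ pairs, so Chebyshev's inequality gives \eqref{omega}. By (G2) we may also assume that $G_\delta[P']\le C_2n$ everywhere, for every $P'\subset\Theta_i$.

\textbf{The choice of $P$.} Fix $x$ with $|f_{\Theta_i}(x)|^2\ge C_3n$. For each $\nu$, let $t_\nu$ be the least scale $t$ such that
\[
G_t[P'](x)>C_2n\quad\text{for some }P'\in\PP\text{ and some }a\ge t\text{ with }P'\subset\Theta_a^\nu .
\]
If there is no such scale, let $t_\nu=\infty$. Put $S_\nu=\bigcup_{a<t_\nu}\Theta_a^\nu$.

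We always have $t_\nu>\delta$, so $S_1=\Theta_i$. On the other hand, $\Theta_i$ meets $O(1)$ of the $s_*$-squares, and so $G_{s_*}[\Theta_i](x)\gtrsim|f_{\Theta_i}(x)|^2$. For large $C_3$ this gives $t_{\nu_*}\le s_*$, and hence $S_{\nu_*}=\emptyset$. Therefore
\[
f_{\Theta_i}=\sum_{\nu<\nu_*}(f_{S_\nu}-f_{S_{2\nu}})=\sum_{\nu<\nu_*}(f_{S_\nu\setminus S_{2\nu}}-f_{S_{2\nu}\setminus S_\nu}).
\]
Each set difference is a disjoint union of sets
\[
P=\Theta_a^\nu\cap\Theta_{a'}^{\nu'},\qquad\nu'\in\{\nu/2,2\nu\},\quad a<t_\nu,\quad a'\ge t_{\nu'} .
\]
Choose such a set satisfying (i), and let $s=\max(a,t_{\nu'})$. Since $s\ge a$, (ii) holds.

If $t\le a$, then $G_t[P](x)\le C_2n$ because $a<t_\nu$. If $t<t_{\nu'}$, the same bound holds because $P\subset\Theta_{a'}^{\nu'}$ and $a'\ge t$. The remaining scale $t=t_{\nu'}$ is handled by (G2). This proves (iii).

Finally, consider the set $P'$ that appears in the definition of $t_{\nu'}$. It has fewer than $\nu'\le2\nu$ points in each $(t_{\nu'}/2)$-band, and $t_{\nu'}\le s$. This proves (iv).
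\end{proof}

\subsection{Proof of Proposition \ref{rect}}

The set where $\min_i|f_{\Theta_i}|^2/n_i<C_3$ contributes at most $C_3\|f_{\Theta_1}\|_2^2/n_1\lesssim E$. At every other point, Lemma \ref{stop} provides a triple $(P_j,s_j,\nu_j)$ for each $j\in\{1,2,3,4\}$. There are $\lessapprox1$ possible choices of the four triples. Fix one, and let $U$ be the set of points at which these four triples satisfy (i)--(iv). By (i), it suffices to prove
\begin{equation}\label{goal}
\int_Ub^4\lessapprox\D^{3/4}E,\qquad b=\min_{1\le j\le4}n_j^{-1/2}|f_{P_j}| .
\end{equation}

Choose $i$ for which $s_i$ is smallest. By symmetry we may assume $i\in\{1,2\}$. Write $P,s,\nu,n$ for $P_i,s_i,\nu_i,n_i$, and put $N=3n/\nu$. Let $\Omega$ be the union of the $s$-cells belonging to $\Theta_i$ that meet $U$. By (iv) and \eqref{omega},
\begin{equation}\label{e1}
N|\Omega|\lessapprox\D E .
\end{equation}

Since $s\le s_j$, (iii) and (G3) show that $|f_{P_j}|^2*V_s\lesssim n_j$ on $U$ for every $j$. So Lemma \ref{local} applies to $u_j=n_j^{-1/2}f_{P_j}$ on each cell of $\Omega$. Part (a) gives
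\begin{equation}\label{e2}
\int_\Omega b^3\lessapprox|\Omega| .
\end{equation}

By (ii), at most $N$ $s$-bands cover $P$. Assign each $s$-square $\tau$ with $P_\tau\ne\emptyset$ to one of these bands that meets $P_\tau$. This partitions $P$ into at most $N$ nonempty sets $P^\ell$, each a union of sets $P_\tau$. Each $P^\ell$ satisfies the hypothesis of Lemma \ref{band} with the normal $\n_\ell$ of its band. Moreover $|\n_\ell\cdot\e_3|\lesssim\rho$, so $|\n_\ell\cdot\e_3|\le1/2$.

Put $H_\ell=|f_{P^\ell}|^3/g_s[P^\ell]$. By (iii) and (G1), we have $\sum_\ell g_s[P^\ell]=g_s[P]\lesssim n$ on $\Omega$. By H\"older's inequality, on $\Omega$,
\[
|f_P|^3\le\Big(\sum_\ell H_\ell^{1/3}g_s[P^\ell]^{1/3}\Big)^3\lesssim Nn\sum_\ell H_\ell .
\]
Now apply Lemma \ref{local}(b), sum over the cells by Cauchy--Schwarz, and use Lemma \ref{band}:
\[
\int_\Omega b^2H_\ell\lesssim|\Omega|^{1/2}\|H_\ell^*\|_2\lessapprox|\Omega|^{1/2}(E\,\#P^\ell)^{1/2}.
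\]
Since $\sum_\ell(\#P^\ell)^{1/2}\le(Nn)^{1/2}$, we obtain
\begin{equation}\label{e3}
\int_\Omega b^5\le n^{-3/2}\int_\Omega b^2|f_P|^3\lessapprox N^{3/2}|\Omega|^{1/2}E^{1/2}.
\end{equation}
Combining \eqref{e2}, \eqref{e3} and \eqref{e1},
\[
\int_Ub^4\le\Big(\int_\Omega b^3\Big)^{1/2}\Big(\int_\Omega b^5\Big)^{1/2}\lessapprox(N|\Omega|)^{3/4}E^{1/4}\lessapprox\D^{3/4}E .
\]
This is \eqref{goal}. \qed

\section{Proof of Theorem \ref{main} -- the general case}

\subsection{A Whitney decomposition}

Let $K_0$ be a constant, large in terms of $\kappa$. Two $s$-squares are \emph{near} if their centers are within $K_0s$ of each other in the maximum norm. Near squares have near parents. Write $\tau\sim\tau'$ if $\tau$ and $\tau'$ are not near but their parents are. Their centers are then at distance between $K_0s$ and $3K_0s$, and each square is related to $O(1)$ others.

Any two points of $\Theta$ either lie over near $\delta$-squares, or lie over related squares at exactly one scale. So for every $P\subset\Theta$,
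\begin{equation}\label{whit}
|f_P|^2=d_P+\sum_{\tau\sim\tau'}f_{P_\tau}\overline{f_{P_{\tau'}}},\qquad|d_P|\lesssim\sum_{\theta\in P}|f_\theta|^2,
\end{equation}
where the sum runs over all scales. We record that
\begin{equation}\label{whit2}
\|d_P\|_\infty\lesssim\#P,\qquad\|d_P\|_1\lesssim E\,\#P,\qquad\sum_{\tau\sim\tau'}(\#P_\tau\,\#P_{\tau'})^{1/2}\lessapprox\#P .
\end{equation}

\begin{lemma}\label{bil}
If $P\subset\Theta$ and $\sigma\sim\sigma'$, then
\[
\|f_{P_\sigma}f_{P_{\sigma'}}\|_2^2\lessapprox\D^{15/16}E\,\#P_\sigma\,\#P_{\sigma'} .
\]
\end{lemma}

\begin{proof}
Apply \eqref{whit} to $P_\sigma$ and to $P_{\sigma'}$, and multiply. By \eqref{whit2} and $L^2$ orthogonality,
\[
\int|f_{P_\sigma}|^2|f_{P_{\sigma'}}|^2=\sum_{\substack{\tau_1\sim\tau_2\\ \tau_1,\tau_2\subset\sigma}}\ \sum_{\substack{\tau_3\sim\tau_4\\ \tau_3,\tau_4\subset\sigma'}}\int f_{P_{\tau_1}}\overline{f_{P_{\tau_2}}}\,\overline{f_{P_{\tau_3}}}f_{P_{\tau_4}}+O(E\,\#P_\sigma\,\#P_{\sigma'}).
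\]
Consider a nonzero integral, and put $\Theta_i=P_{\tau_i}$. There are points $\xi_i\in\NN(\Theta_i)$ with $\xi_2-\xi_1=\xi_4-\xi_3$. Let $s,t,t'$ be the sides of $\sigma,\tau_1,\tau_3$. With constants independent of $K_0$,
\[
\rho=|\xi_2-\xi_1|\sim K_0t\sim K_0t',\qquad\rho'=|\xi_3-\xi_1|\sim K_0s,\qquad K_0t\le s .
\]
Each $\NN(\Theta_i)$ has diameter $O(t)$. So for large $K_0$ the sets $\Theta_i$ form a rectangle.

Put $n_i=\#\Theta_i$ and $u_i=n_i^{-1/2}|f_{\Theta_i}|$. By H\"older's inequality, Proposition \ref{rect} and \eqref{defD},
\[
\int u_1u_2u_3u_4\le\|\min u_i\|_4\,\|\max u_i\|_4^3\lessapprox(\D^{3/4}E)^{1/4}(\D E)^{3/4}=\D^{15/16}E .
\]
Multiply by $(n_1n_2n_3n_4)^{1/2}$ and sum, using the last bound in \eqref{whit2}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $P\subset\Theta$. By \eqref{whit}, \eqref{whit2} and Lemma \ref{bil},
\[
\|f_P\|_4^2\le\|d_P\|_2+\sum_{\sigma\sim\sigma'}\|f_{P_\sigma}f_{P_{\sigma'}}\|_2\lessapprox\D^{15/32}E^{1/2}\,\#P .
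\]
Since $P$ is arbitrary, $\D\lessapprox\D^{15/16}$. The number $\D$ is finite because $\Theta$ is finite. Hence $\D\lessapprox1$. \qed

\section{Showing $D_\Sigma(R)\lesssim(\log R)^c$ from Theorem \ref{main}}

As noted in \S\ref{setup}, Theorem \ref{main} remains true when the boxes are dilated by a bounded factor. We use this freely.

\subsection{The sphere}

It suffices to prove
\begin{equation}\label{ball}
\Big\|\sum_\theta f_\theta\Big\|_{L^4(B)}\lessapprox\Big(\sum_\theta\|f_\theta\|_4^2\Big)^{1/2}
\end{equation}
for balls $B$ of radius $R$. Indeed, one then applies \eqref{ball} to the functions $\chi_Bf_\theta$, where $\chi_B$ is a Schwartz cutoff with Fourier support in $B(0,1/R)$, and sums over a cover of $\R^3$ by Minkowski's inequality.

Normalize so that $\max\|f_\theta\|_4=1$. The terms with $\|f_\theta\|_4\le1/R$ contribute $O(1)$. The others fall into $O(\log R)$ dyadic classes. So we may assume that there are $n$ terms, all with $\|f_\theta\|_4\sim1$.

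Let $W_\theta$ and $\varphi_\theta$ be the functions of \S\ref{weights} for the norm dual to $\theta$, and let $a_\theta^2=|f_\theta|^2*W_\theta$. Then $|f_\theta|\lesssim a_\theta\lesssim1$ and $\|a_\theta\|_4\lesssim1$. For dyadic $\lambda$ with $R^{-5}\le\lambda\lesssim1$, put
\[
f_{\theta,\lambda}=(\one_{\{\lambda<a_\theta\le2\lambda\}}*\varphi_\theta)f_\theta .
\]
This function has Fourier support in a bounded dilate of $\theta$. By (W3),
\[
\|f_{\theta,\lambda}\|_\infty\lesssim\lambda,\qquad\|f_{\theta,\lambda}\|_2^2\lesssim\int_{\{a_\theta>\lambda\}}a_\theta^2\lesssim\lambda^{-2},\qquad\Big\|f_\theta-\sum_\lambda f_{\theta,\lambda}\Big\|_\infty\lesssim R^{-5}.
\]
Theorem \ref{main} gives $\|\sum_\theta f_{\theta,\lambda}\|_4^4\lessapprox n^2$ for each of the $O(\log R)$ values of $\lambda$. The remainder contributes $O(1)$ in $L^4(B)$. This proves \eqref{ball}.

\subsection{The paraboloid}

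Consider the affine map
\[
(\xi,\eta)\longmapsto\Big(R^{-1/2}\xi,\ 1-\frac{\eta}{2R}\Big),\qquad(\xi,\eta)\in\R^2\times\R .
\]
If $|\xi|\lesssim1$ and $\eta=|\xi|^2+O(R^{-1})$, then the image has squared length $1+O(R^{-2})$. So the boxes covering $\mathbb P^2$ are mapped to sets of diameter $O(R^{-1})$ within $O(R^{-2})$ of the sphere, and any ball of radius $R^{-1}$ meets $O(1)$ of these sets. Decoupling inequalities are invariant under affine maps of frequency space. The estimate for the sphere at scale $R^2$ therefore gives $D_{\mathbb P^2}(R)\lesssim(\log R)^c$. This completes the proof of Theorem \ref{dec}. \qed

\section*{Appendix}

We prove Corollary \ref{eig} in a slightly stronger form, which allows the frequencies to lie in a thin shell. Let $\Lambda^*$ be the dual lattice of $\Lambda$, let $\mu\ge2$, and let
\[
u(x)=\sum_{k\in\Lambda^*,\ ||k|-\mu|\le1/\mu}c_ke^{2\pi ik\cdot x}.
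\]
Take $R=\mu^2$. The points $k/\mu$ lie within $R^{-1}$ of $S^2$, and each box $\theta$ contains $O_\Lambda(1)$ of them.

Fix a nonzero Schwartz function $\chi$ with Fourier support in the unit ball. For $T\ge R$, apply Theorem \ref{dec}, with slightly dilated boxes, to $\chi(x/T)u(x/\mu)$. This gives
\[
\int|\chi(x/T)|^4|u(x/\mu)|^4\,dx\le C_\Lambda(\log\mu)^{4c}\,T^3\Big(\sum_k|c_k|^2\Big)^2 .
\]
Divide by $T^3$ and let $T\to\infty$. By periodicity, the left side tends to $\|\chi\|_4^4$ times the mean of $|u|^4$ over $\mathbb T$. Hence
\[
\|u\|_{L^4(\mathbb T)}\le C_\Lambda(\log\mu)^c\|u\|_{L^2(\mathbb T)} .
\]
Corollary \ref{eig} follows by taking $\mu=\lambda/2\pi$, since bounded values of $\lambda$ are trivial.

For $\Lambda=\Z^3$ and coefficients in $\{0,1\}$, the fourth moment counts solutions of a linear equation.

\begin{corollary}
Let $m\ge2$, and let $A$ be any set of integer solutions of $x^2+y^2+z^2=m$. Then
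\[
\#\{(k_1,k_2,k_3,k_4)\in A^4:\ k_1+k_2=k_3+k_4\}\lesssim(\log m)^{4c}|A|^2 .
\]
\end{corollary}

The bound $C_\epsilon|A|^{2+\epsilon}$ of \cite{JW} does not involve $m$, and it is better for very small sets. When $|A|$ is at least a fixed power of $m$, the corollary replaces the factor $|A|^\epsilon$ by a power of $\log|A|$.

\begin{thebibliography}{99}

\bibitem{Ben} J. Bennett, \emph{Aspects of multilinear harmonic analysis related to transversality}, Contemp. Math. \textbf{612} (2014), 1--28.

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006), 261--302.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015), 351--389.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

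\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo and Y. Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.

\bibitem{GLY} S. Guo, Z. K. Li and P.-L. Yung, \emph{Improved discrete restriction for the parabola}, Math. Res. Lett. \textbf{30} (2023).

\bibitem{Guth} L. Guth, \emph{The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. \textbf{205} (2010), 263--286.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem{GMW} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. \textbf{26} (2024), 875--917.

\bibitem{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019), 1844--1863.

\bibitem{HK} S. Herr and B. Kwak, \emph{Strichartz estimates and global well-posedness of the cubic NLS on $\mathbb T^2$}, Forum Math. Pi \textbf{12} (2024).

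\bibitem{JW} Y. Jing and S. Wu, \emph{Near diagonal additive energy bound for points on algebraic surfaces}, arXiv:2608.14467.

\bibitem{Li} Z. K. Li, \emph{Effective $\ell^2$ decoupling for the parabola}, Mathematika \textbf{66} (2020), 681--712.

\bibitem{LY} Z. K. Li and P.-L. Yung, \emph{An improved high-low method for the parabola}, arXiv:2609.33949.

\bibitem{PS} J. Pach and M. Sharir, \emph{Repeated angles in the plane and related problems}, J. Combin. Theory Ser. A \textbf{59} (1992), 12--22.

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.

\bibitem{TT} H. Takaoka and N. Tzvetkov, \emph{On 2D nonlinear Schr\"odinger equations with data on $\R\times\mathbb T$}, J. Funct. Anal. \textbf{182} (2001), 427--442.

\bibitem{WX} M. Wang and Y. Xiong, \emph{Strichartz estimates on two-dimensional irrational tori}, arXiv:2610.09689.

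\end{thebibliography}

\end{document}
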